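\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Pairs of quadrics and the smallest point on a typical elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Order the elliptic curves $E/\Q$ by their naive height $H(E)$.
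We prove that for $100\%$ of them, with a power saving, every nonzero rational point has canonical height at least $(\frac43-\eps)\log H(E)$.
This raises the constant in the statistical form of Lang's height conjecture from Le Boudec's $\frac7{24}$ to $\frac43$.
The proof uses $4$-descent to move the problem to the space of pairs of quaternary quadratic forms.
There we show that almost no pair with coefficients of size $T$ has a common rational zero of height less than $T^{9/2-\eps}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Every elliptic curve $E/\Q$ has a unique equation
\[
E_{a,b}\colon y^2=x^3+ax+b
\]
with $a,b\in\Z$ such that no prime $p$ satisfies both $p^4\mid a$ and $p^6\mid b$.
Its naive height is $H(E)=\max(4|a|^3,27b^2)$, and the number of curves with $H(E)\le Y$ is of order $Y^{5/6}$.
We normalize the canonical height on $E(\Q)$ by $\hat h(P)=\frac12\lim_n 4^{-n}h(x(2^nP))$, where $h$ is the logarithmic Weil height.

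Lang \cite{Lan78} conjectured that there is an absolute constant $c>0$ such that
\begin{align}\label{eq: Lang}
\hat h(P)\ge c\log|\Delta_E|
\end{align}
for every nontorsion $P\in E(\Q)$, where $\Delta_E$ is the minimal discriminant.
Hindry and Silverman \cite{HS88} proved this with a constant depending on the Szpiro ratio of $E$.
A constant valid for all curves must be small.
For example, the point $(0,n)$ on $y^2=x^3+ax+n^2$ has canonical height at most $\frac1{12}\log H(E)+O(1)$.

A typical curve should behave very differently.
Suppose $E$ has rank one, and that the derivative $L'(E,1)$, the Tamagawa numbers and the order of the Tate--Shafarevich group all have size $H(E)^{o(1)}$.
Then the Birch--Swinnerton-Dyer formula predicts a generator of canonical height about $H(E)^{1/12}$.
This leads to the following problem: \emph{for which constants $c$ does \eqref{eq: Lang} hold for $100\%$ of elliptic curves?}
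The heuristic suggests that every $c$ is admissible.
Le Boudec \cite{LB19} proved that every $c<7/24$ is admissible, by counting integer solutions of the Weierstrass equation with $a$ and $b$ among the variables.
This is the best result we know of in the literature.

Laga and Thorne \cite{LT24,LT25} have obtained density-one height bounds for Jacobians of odd hyperelliptic curves of any genus, by another method.
They attach to a rational point an integral orbit in a representation that parametrizes $2$-coverings.
A point of small height forces this orbit into the cusp of a fundamental domain, and they show that few orbits lie there.

\subsection{Results}

Our main result multiplies Le Boudec's constant by more than four.

\begin{theorem}\label{thm: main}
For every $\eps>0$ there exists $\delta>0$ with the following property.
The number of elliptic curves $E/\Q$ with $H(E)\le Y$ that have a nonzero point $P\in E(\Q)$ satisfying
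\[
\hat h(P)\le\left(\frac43-\eps\right)\log H(E)
\]
is $O_\eps(Y^{5/6-\delta})$.
\end{theorem}

Since $|\Delta_E|\ll H(E)$, every $c<4/3$ is admissible in \eqref{eq: Lang}.
A positive proportion of elliptic curves have rank one \cite{BSk14}, so the lower bound also holds for $100\%$ of the curves of positive rank.
In terms of coordinates, it has the following consequence.

\begin{corollary}\label{cor: coordinates}
Let $\eps>0$.
For $100\%$ of the curves $E=E_{a,b}$, every rational point with $x$-coordinate $m/e^2$ in lowest terms satisfies $|m|\ge H(E)^{8/3-\eps}$ or $|e|\ge H(E)^{5/4-\eps}$.
In particular, $100\%$ of the curves have no integral point with $|x|<H(E)^{8/3-\eps}$.
\end{corollary}

\begin{remark}
Theorem \ref{thm: main} does not completely solve the problem stated above.
We do not prove that every constant is admissible, and we have no reason to think that $4/3$ is optimal.
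\end{remark}

To explain the proof, let $V$ be the space of pairs $v=(q_1,q_2)$ of quadratic forms in four variables, and let $C_v\subset\P^3$ be the scheme $q_1=q_2=0$.
A point $P\in E(\Q)$ determines a $4$-covering $C_v\to E$ together with a rational point $Q\in C_v(\Q)$ above $P$.
Write $H(E)=X^{12}$.
For most $E$ we can take $v$ to be integral with coefficients of size about $T=X^{1/2}$, and then
\begin{align}\label{eq: outline}
\hat h(P)\approx 7\log X+4\log|Q|,
\end{align}
where $|Q|$ is the exponential height of $Q$.
The trivial bound $|Q|\ge1$ gives the constant $7/12$; this much is an analogue for $4$-coverings of the argument of Laga and Thorne.
The rest comes from our second result, which shows that $Q$ is usually large.
Let $N(T,U)$ be the number of pairs $(v,Q)$, where $v\in V(\Z)$ has norm at most $T$, $C_v$ is a smooth curve, and $Q\in C_v(\Q)$ satisfies $|Q|\le U$.

\begin{theorem}\label{thm: count}
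For all $T,U\ge2$ and $\eps>0$ we have
\[
N(T,U)\ll_\eps(TU)^\eps\left(T^{18}+T^{14}U^{4/3}+T^{11}U^2\right).
\]
\end{theorem}

There are about $T^{20}$ integral pairs of norm at most $T$, so almost none of them has a rational zero of height at most $T^{9/2-\eps}$.
Substituting $|Q|=X^{9/4}$ in \eqref{eq: outline} gives $16\log X=\frac43\log H(E)$.

\begin{remark}
The pairs vanishing at $(1:0:0:0)$ already contribute $\gg T^{18}$ when $T$ is large.
So Theorem \ref{thm: count} is sharp, up to the factor $T^\eps$, when $U\le T^3$.
The exponent $9/2$ also has a simple meaning.
The quadrics through $Q$ form a lattice of rank $9$ and covolume about $|Q|^2$, and $|Q|=T^{9/2}$ is the height at which this covolume reaches the volume of a ball of radius $T$.
\end{remark}

We prove Theorem \ref{thm: count} by sorting the points $Q$ according to the successive minima of this lattice.
Lattices of forms vanishing at a point were studied in this way by Browning, Le Boudec and Sawin \cite{BLS23} in their work on Fano hypersurfaces.
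If $Q$ lies on at least seven independent small quadrics, we use Minkowski's second theorem.
If it lies on fewer, we count $Q$ as a point of a small quadric or conic, using a uniform estimate of Heath-Brown \cite{HB02}.

\subsection{Organization}

In Section \ref{sec: pairs} we recall the invariant theory of pairs of quadrics, compare heights along the covering map, and show that most integral orbits have a small representative.
Section \ref{sec: count} contains the proof of Theorem \ref{thm: count}.
In Section \ref{sec: elliptic} we deduce Theorem \ref{thm: main} and Corollary \ref{cor: coordinates}.

\subsection{Notation}

\begin{itemize}
\item We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$.
Implied constants depend at most on the small parameters $\eps$ and $\eta$.
\item We identify $Q\in\P^3(\Q)$ with a primitive vector in $\Z^4$ representing it, and $|Q|$ is the Euclidean length of this vector.
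\item The norm $\|q\|$ of a quadratic form on a Euclidean space is the Frobenius norm of its Gram matrix in an orthonormal basis.
For this norm, restriction to a subspace is an orthogonal projection.
Linear forms $m,m'$ satisfy $|m||m'|/\sqrt2\le\|mm'\|\le|m||m'|$.
For $v=(q_1,q_2)$ we put $\|v\|^2=\|q_1\|^2+\|q_2\|^2$.\item For a nonzero integer $n$, let $\sigma(n)=\prod_{p^2\mid n}p^{v_p(n)}$ be its squarefull part.
\end{itemize}

\section{Pairs of quadrics}\label{sec: pairs}

\subsection{Invariants and coverings}

Let $V(\Z)$ be the lattice of pairs of quadratic forms in $z=(z_1,\dots,z_4)$ with integer coefficients.
The group $G=\SL_2\times\SL_4$ acts on $V$.
Write $v=(q_1,q_2)$ as $(\frac12z^tAz,\frac12z^tBz)$ with $A,B$ symmetric, and consider the binary quartic form
\[
g_v(s,t)=\det(sA+tB).
\]
Let $I(v)$ and $J(v)$ be the classical invariants of $g_v$, and let $\Delta(v)=(4I^3-J^2)/27$ be its discriminant.
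They have degrees $8$, $12$ and $24$ in $v$.
Let $g_v^*$ be the Hessian determinant of $g_v$, and define
\begin{align*}
\tau_v(z)&=\left(z^tA\adj(B)Az,\ -z^tB\adj(A)Bz\right),\\
\Theta_v(z)&=g_v^*(\tau_v(z)),\qquad \Omega_v(z)=g_v(\tau_v(z)).
\end{align*}
The polynomials $\Theta_v(z)$ and $\Omega_v(z)$ have integer coefficients and degree $8$ in $z$.
Their degrees in $v$ are $28$ and $24$ respectively.

The following facts are classical; see \cite{MSS96,AKM01,Fis08}.

\begin{proposition}\label{prop: classical}
\begin{enumerate}
\item The invariants $I,J$ generate $\C[V]^G$.
The scheme $C_v$ is a smooth curve if and only if $\Delta(v)\ne0$.
In that case $C_v$ is geometrically connected of genus one, $v$ has finite stabilizer in $G$, and every member of the pencil spanned by $q_1,q_2$ has rank at least $3$.
\item Suppose $\Delta(v)\ne0$.
The Jacobian of $C_v$ is $E_v\colon y^2=x^3-27I(v)x-27J(v)$.
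The $4$-covering map $\varphi_v\colon C_v\to E_v$ factors through the $2$-covering $y^2=g_v(s,t)$, whose points with $y=0$ map to the origin.
There is an absolute constant $\kappa\in\Q^\times$ such that $x\circ\varphi_v=\kappa\,\Theta_v/\Omega_v$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop: orbit}
There is a finite set $\mathcal S\subset\Q^\times$ with the following property.
Let $E=E_{a,b}$ with $ab\ne0$, and let $P\in E(\Q)\setminus2E(\Q)$.
Then there exist $\nu\in\mathcal S$ and a $G(\Z)$-orbit in $V(\Z)$ such that for every $v$ in this orbit:
\begin{enumerate}
\item $-27I(v)=\nu^4a$ and $-27J(v)=\nu^6b$, and hence $3^{12}\Delta(v)=-\nu^{12}(4a^3+27b^2)$;
\item $g_v$ has no zero in $\P^1(\Q)$;
\item there is a point $Q\in C_v(\Q)$ with $\nu^2x(P)=\kappa\,\Theta_v(Q)/\Omega_v(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $E\to E$, $R\mapsto4R+P$, is a $4$-covering with a rational point above $P$.
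Cremona, Fisher and Stoll \cite[Theorem 1.1]{CFS10} show that every locally soluble $4$-covering of $E$ has a model $v\in V(\Z)$ whose discriminant is $\Delta_E$.
Their discriminant is a fixed constant multiple of $\Delta(v)$.
The isomorphism $E\simeq E_v$ gives $\nu\in\Q^\times$ as in Part 1.
The ratio $\Delta_E/(4a^3+27b^2)$ takes only finitely many values as $E$ varies, so the same is true of $\nu$.

Since $ab\ne0$, the isomorphism $E\simeq E_v$ is unique up to sign, and Part 3 follows from Proposition \ref{prop: classical}.
The rational points of the intermediate $2$-covering map onto the coset $P+2E(\Q)$.
This coset does not contain the origin, which proves Part 2.
\end{proof}

\subsection{Heights on coverings}

We now make one half of \eqref{eq: outline} precise.
Explicit comparisons of this kind for individual coverings are due to Fisher and Sills \cite{FS12}.
We need a version that is uniform in $v$ and loses nothing at primes dividing $\Delta(v)$ exactly once.

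\begin{lemma}\label{lem: no common zero}
\begin{enumerate}
\item If $v\in V(\C)$ and $\Delta(v)\ne0$, then $\Theta_v$ and $\Omega_v$ have no common zero on $C_v$.
\item Let $v\in V(\Z)$, let $Q\in C_v(\Q)$, and let $p\ge5$ be a prime dividing both $\Theta_v(Q)$ and $\Omega_v(Q)$.
Then $p^2\mid\Delta(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\C$ in Part 1 and over $\Z_p$ in Part 2.
Let $Q$ be a point of $C_v$, and suppose first that the covectors $AQ$ and $BQ$ are linearly independent (modulo $p$, in Part 2).
This is automatic in Part 1.
A change of basis multiplies $g_v$ and $\tau_v(Q)$ by units, so we may assume that $Q=e_1$, $AQ=e_3^*$ and $BQ=e_4^*$.
Then the entries $A_{11},A_{12},B_{11},B_{12}$ vanish, and
\[
\tau_v(Q)=\left(\adj(B)_{33},-\adj(A)_{44}\right)=(-B_{22},A_{22}).
\]
In Part 1 this vector is nonzero, since otherwise $C_v$ would contain the line spanned by $e_1,e_2$.
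A binary quartic with distinct roots has no root in common with its Hessian, so Part 1 follows.

For Part 2, we use two sufficient conditions for $p^2$ to divide the discriminant of a quartic $g=\alpha s^4+\beta s^3t+\gamma s^2t^2+\cdots$ over $\Z_p$.
\begin{itemize}
\item[(a)] $p^2\mid\alpha$ and $p\mid\beta$.
Indeed, the discriminant lies in the ideal $(\alpha,\beta^2)$.
\item[(b)] $g$ is congruent modulo $p$ to the square of a quadratic form.
Indeed, the discriminant and all its first derivatives vanish at squares.
\end{itemize}
If $\tau_v(Q)\equiv0\bmod p$, then the upper left $2\times2$ block of $sA+tB$ vanishes modulo $p$, so (b) applies.
Otherwise $\tau_v(Q)$ is primitive.
The matrix $-B_{22}A+A_{22}B$ has upper left block zero, so its determinant $\Omega_v(Q)$ is a square in $\Z_p$.
Move $\tau_v(Q)$ to $(1,0)$ by an element of $\SL_2(\Z_p)$.
The resulting quartic has $\alpha=\Omega_v(Q)$ and $24\alpha\gamma-9\beta^2=\Theta_v(Q)$, so (a) applies.

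It remains to treat the case where $AQ$ and $BQ$ are dependent modulo $p$.
After acting by $G(\Z_p)$, we may assume that $Q=e_1$ and $AQ\equiv0\bmod p$.
The $(1,1)$ entry of $sA+tB$ is zero.
So every nonzero term of its determinant contains an entry from the first row and a different entry from the first column.
Both entries are congruent to multiples of $t$ modulo $p$, and (a) applies again.
\end{proof}

\begin{proposition}\label{prop: height comparison}
There is an integer $n_0\ge1$ with the following property.
If $v\in V(\Z)$ satisfies $\Delta(v)\ne0$ and $\|v\|\le T$, and if $Q\in C_v(\Q)$, then
\[
\frac{\max\left(|\Theta_v(Q)|,\,T^4|\Omega_v(Q)|\right)}{\gcd\left(\Theta_v(Q),\Omega_v(Q)\right)}
\gg\left(\frac{|\Delta(v)|}{T^{24}\,\sigma(\Delta(v))}\right)^{n_0}T^{28}|Q|^8.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem: no common zero}(1) and the Nullstellensatz, there are positive integers $c,n_0$ such that
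\[
c\,\Delta(v)^{n_0}z_i^{n_0}\in\left(q_1,q_2,\Theta_v,\Omega_v\right)\subset\Z[v,z]\qquad(1\le i\le4).
\]
Evaluate these identities at the real point $(v/T,Q/|Q|)$, which lies in a fixed bounded set.
By homogeneity, the numerator in the proposition is $\gg(|\Delta(v)|/T^{24})^{n_0}T^{28}|Q|^8$.
Now evaluate them at $(v,Q)$.
Since $Q$ is primitive, the denominator divides $c\,\Delta(v)^{n_0}$.
By Lemma \ref{lem: no common zero}(2), it is therefore at most $c\,(6\sigma(\Delta(v)))^{n_0}$.
\end{proof}

\subsection{Orbits without a small representative}

\begin{lemma}\label{lem: real representatives}
If $v\in V(\R)$ and $\Delta(v)\ne0$, then $G(\R)\cdot v$ contains a vector of norm $O(|I(v)|^{1/8}+|J(v)|^{1/12})$.
\end{lemma}

\begin{proof}
Let $\mathcal M\subset V(\R)$ be the closed cone of vectors $w$ with $\langle\xi w,w\rangle=0$ for all $\xi\in\Lie G(\R)$.
By the Kempf--Ness theorem \cite{KN79}, the complex orbit of such a vector is closed.
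So $I$ and $J$ have no common zero on $\mathcal M\setminus\{0\}$.
By compactness and homogeneity, $\|w\|\ll|I(w)|^{1/8}+|J(w)|^{1/12}$ on $\mathcal M$.
A vector $w$ of least norm in the closure of $G(\R)\cdot v$ lies in $\mathcal M$ and has the same invariants as $v$.
It is nonzero, so the orbit itself contains a vector of norm at most $2\|w\|$.
\end{proof}

The next proposition is a variant of the cusp estimate of Bhargava and Shankar \cite{BS13}, and its proof uses their reducibility conditions.
We give the details, since we also need to bound the shallow part of the cusp.

\begin{proposition}\label{prop: cusp}
Let $R,Z\ge1$.
Consider the $G(\Z)$-orbits of vectors $v\in V(\Z)$ such that $\Delta(v)\ne0$, $|I(v)|\le R^8$, $|J(v)|\le R^{12}$, and $g_v$ has no zero in $\P^1(\Q)$.
All but $O(R^{20}Z^{-1/7})$ of these orbits contain a vector of norm at most $RZ$.
\end{proposition}

\begin{proof}
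View $v$ as the trilinear form $((s,t),y,z)\mapsto y^t(sA+tB)z$.
By Lemma \ref{lem: real representatives}, there are Euclidean norms on $\R^2$ and $\R^4$, giving $\Z^2$ and $\Z^4$ covolume one, for which this form has norm $O(R)$.
Choose positively oriented reduced bases $f_1,f_2$ of $\Z^2$ and $e_1,\dots,e_4$ of $\Z^4$ for these norms.
There are powers of two $\rho_0,\dots,\rho_3\ge1$ such that
\[
|f_1|\asymp\rho_0^{-1/2},\qquad|f_2|\asymp\rho_0^{1/2},\qquad|e_i|\asymp\ell_i,
\]
where the $\ell_i$ are defined by $\ell_{i+1}=\rho_i\ell_i$ and $\ell_1\ell_2\ell_3\ell_4=1$.
In these bases,
\begin{align}\label{eq: box}
A_{ij}\ll\alpha_{ij}:=R\rho_0^{-1/2}\ell_i\ell_j,\qquad B_{ij}\ll\beta_{ij}:=R\rho_0^{1/2}\ell_i\ell_j.
\end{align}
We bound the number of orbits giving rise to a fixed tuple $(\rho_0,\dots,\rho_3)$.

The bounds \eqref{eq: box} survive, with a larger absolute constant, if we replace $f_2$ by $f_2+cf_1$ and $e_j$ by $e_j+\sum_{i<j}c_{ij}e_i$, for integers $|c|\le\rho_0$ and $|c_{ij}|\le\ell_j/\ell_i$.
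The stabilizer of $v$ is finite, so it contains no nontrivial unipotent element.
Each orbit therefore has at least
\begin{align}\label{eq: multiplicity}
\rho_0\prod_{i<j}\ell_j/\ell_i=\rho_0\rho_1^3\rho_2^4\rho_3^3
\end{align}
representatives satisfying \eqref{eq: box}.

We claim that $\alpha_{14},\alpha_{23},\beta_{13},\beta_{22}\gg1$.
If $\alpha_{14}$ is sufficiently small, then the first row of $A$ vanishes.
If $\alpha_{23}$ is sufficiently small, then the first two rows of $A$ are multiples of $e_4^*$.
In both cases $\det A=0$, so $g_v$ has a rational zero.
If $\beta_{13}$ is sufficiently small, then $e_1$ is a point of $C_v$ at which $q_1,q_2$ have dependent gradients.
If $\beta_{22}$ is sufficiently small, then $C_v$ contains a line.
In both cases $\Delta(v)=0$.
This proves the claim.

It follows that all but six of the twenty numbers $\alpha_{ij},\beta_{ij}$ with $i\le j$ are $\gg1$.
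Comparing each of the remaining six with the four numbers in the claim, we find
\begin{align*}
\alpha_{11}^{-1}&\ll\rho_1\rho_2\rho_3, &
\alpha_{13}^{-1}&\ll\min(\rho_0,\rho_3)\le\rho_0^{1/4}\rho_3^{3/4},\\
\alpha_{12}^{-1}&\ll\rho_2\rho_3, &
\alpha_{22}^{-1}&\ll\min(\rho_0,\rho_2)\le\rho_0^{1/2}\rho_2^{1/2},\\
\beta_{11}^{-1}&\ll\rho_1\rho_2, &
\beta_{12}^{-1}&\ll\min(\rho_1,\rho_2)\le\rho_1^{3/4}\rho_2^{1/4}.
\end{align*}
Since $\prod_{i\le j}\alpha_{ij}\beta_{ij}=R^{20}$, the number of integer solutions of \eqref{eq: box} is
\[
\ll\prod_{i\le j}\max(1,\alpha_{ij})\max(1,\beta_{ij})\ll R^{20}\rho_0^{3/4}\rho_1^{11/4}\rho_2^{15/4}\rho_3^{11/4}.
\]
Dividing by \eqref{eq: multiplicity}, we obtain $O(R^{20}\rho^{-1/4})$ orbits, where $\rho=\rho_0\rho_1\rho_2\rho_3$.

Finally, a solution of \eqref{eq: box} has norm $\ll\beta_{44}\le R\rho^{3/2}$.
So an orbit with no vector of norm at most $RZ$ has $\rho\gg Z^{2/3}$.
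There are $O((1+\log\rho)^3)$ tuples with a given product $\rho$, and summing over powers of two $\rho\gg Z^{2/3}$ gives the result.
\end{proof}

\section{Counting pairs of quadrics with a small point}\label{sec: count}

This section proves Theorem \ref{thm: count}.

\subsection{Preliminaries}

We use the following standard facts about a lattice of bounded rank with successive minima $\lambda_1\le\dots\le\lambda_n$; see \cite{Cas59}.
Its covolume is $\asymp\prod\lambda_i$.
It has a basis whose lengths are $\asymp\lambda_i$, and equal to $\lambda_i$ if $n\le3$.
It contains $\asymp\prod\max(1,t/\lambda_i)$ vectors of length at most $t$.
The minima of its dual are $\asymp\lambda_n^{-1},\dots,\lambda_1^{-1}$.
Moreover, a primitive sublattice of $\Z^4$ has the same covolume as its annihilator.

\begin{lemma}\label{lem: sublattices}
The number of rank $3$ sublattices of $\Z^4$ with successive minima $\asymp h_1,h_2,h_3$ is $O(h_1^6h_2^4h_3^2)$.
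The number of rank $2$ sublattices with successive minima $\asymp d_1,d_2$ is $O(d_1^5d_2^3)$.
\end{lemma}

\begin{proof}
There are $O(\prod h_j^4)$ triples of integer vectors of lengths $O(h_j)$.
By adding multiples of earlier basis vectors to later ones, we see that each lattice in question has $\gg\prod_{i<j}h_j/h_i$ bases among these triples.
The rank $2$ case is proved in the same way.
\end{proof}

\begin{lemma}[Heath-Brown]\label{lem: HB}
Let $u\ge1$.
A quadric of rank at least $3$ in $\P^3_\Q$ has $O(u^{2+\eps})$ rational points with $|Q|\le u$.
A smooth conic in $\P^3_\Q$ has $O(u^{1+\eps})$ such points.
The implied constants depend only on $\eps$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2]{HB02}, a quadratic form of rank at least $3$ in $n$ variables has $O_{n,\eps}(u^{n-2+\eps})$ primitive zeros of size at most $u$, uniformly in its coefficients.
The first claim is the case $n=4$.
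For the second, project the plane of the conic isomorphically to $\P^2$ by forgetting a suitable coordinate, and take $n=3$.
\end{proof}

\subsection{The lattice of quadrics through a point}

Fix $T,U\ge2$.
Call $Q\in\P^3(\Q)$ \emph{relevant} if $|Q|\le U$ and $Q$ lies on a smooth curve $C_v$ with $v\in V(\Z)$ and $\|v\|\le T$.
We attach the following data to a relevant point $Q$.
\begin{itemize}
\item $u=|Q|$.
\item $L_Q$ is the lattice of integral linear forms vanishing at $Q$.
Its successive minima are $h_1\le h_2\le h_3$, and $m_1,m_2,m_3$ is a basis with $|m_i|=h_i$.
We have $h_1h_2h_3\asymp u$.
\item $\Lambda_Q$ is the lattice of integral quadratic forms vanishing at $Q$.
Its successive minima are $\lambda_1\le\dots\le\lambda_9$.
Evaluation at $Q$ is a primitive linear functional of norm $u^2$, so $\lambda_1\cdots\lambda_9\asymp u^2$.
\item $n_Q$ is the number of $q\in\Lambda_Q$ with $\|q\|\le2T$.
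These forms span a $\Q$-vector space $W_Q$, whose dimension we call $k$.
\end{itemize}
With this notation,
\begin{align}\label{eq: second moment}
N(T,U)\le\sum_{Q\text{ relevant}}n_Q^2,
\end{align}
and
\begin{align}\label{eq: nQ}
n_Q\asymp\frac{T^k}{\lambda_1\cdots\lambda_k}\asymp\frac{T^k\lambda_{k+1}\cdots\lambda_9}{u^2}.
\end{align}

\begin{lemma}\label{lem: minima}
Let $Q$ be relevant.
\begin{enumerate}
\item $\lambda_7\le h_2$ and $\lambda_9\le h_3$.
\item If $h_1\le2T$ then $k\ge6$. If $h_2\le2T$ then $k\ge8$.
\item If $h_1>2T$, then a shortest nonzero vector of $\Lambda_Q$ is a form of rank at least $3$.
\item If $k=6$, then $n_Q\ll T^5/h_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $m_iz_j$ lies in $\Lambda_Q$ and has norm at most $h_i$.
These forms span a space of dimension $4$ for $i=1$, of dimension $7$ for $i\le2$, and of dimension $9$ for $i\le3$.
This proves Part 1.

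Let $C_v$ be a smooth curve through $Q$ with $v=(q_1,q_2)$ of norm at most $T$, so that $q_1,q_2\in W_Q$.
These two forms are independent modulo $m_1$, since no member of their pencil has rank at most $2$.
They do not both vanish on the line $m_1=m_2=0$, since $C_v$ contains no line.
This proves Part 2.

Suppose that $q\in\Lambda_Q$ has rank $1$ or $2$.
If $q$ factors over $\Q$, then it is a product of two integral linear forms, one of which vanishes at $Q$.
Otherwise $Q$ lies in the kernel of $q$, so a nonzero partial derivative of $q$ vanishes at $Q$.
In either case $h_1\le2\|q\|$.
Since $\lambda_1\le T$, this proves Part 3.

If $k=6$, then \eqref{eq: nQ} and Part 1 give $n_Q\ll T^6h_2h_3^2/u^2\asymp T^6/(h_1^2h_2)$.
By Part 2 we have $h_2>2T$, which proves Part 4.
\end{proof}

In the rest of this section we split the sum \eqref{eq: second moment} according to the value of $k$, and restrict $u$ and the various successive minima to dyadic intervals.
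This costs a factor $(\log TU)^{O(1)}$.
We write $f\lesssim g$ if $f\ll(TU)^\eps g$ for every $\eps>0$.
The point $Q$ is determined by $L_Q$, so by Lemma \ref{lem: sublattices} the number of $Q$ with $h_1,h_2,h_3$ in given dyadic intervals is
\begin{align}\label{eq: number of Q}
\ll h_1^6h_2^4h_3^2\asymp u^4h_1^2/h_3^2.
\end{align}

\subsection{Points on many small quadrics}

\begin{lemma}\label{lem: k at least 8}
The points with $k\ge8$ contribute $\lesssim T^{18}+T^{16}U^{2/3}$ to \eqref{eq: second moment}.
\end{lemma}

\begin{proof}
By \eqref{eq: nQ} and Lemma \ref{lem: minima}(1), we have $n_Q\ll T^9/u^2$ if $k=9$, and $n_Q\ll T^8h_3/u^2$ if $k=8$.
By \eqref{eq: number of Q}, each dyadic range contributes $O(T^{18}+T^{16}h_1^2)$.
Since $h_1\ll U^{1/3}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem: k 7}
The points with $k=7$ contribute $\lesssim T^{14}U^{4/3}$ to \eqref{eq: second moment}.
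\end{lemma}

\begin{proof}
Here $h_2>2T$, by Lemma \ref{lem: minima}(2).
Let $\Pi\subset\Z^4$ be the rank $2$ lattice defined by $m_1=m_2=0$.
Write $d$ for its covolume and $d_1\le d_2$ for its minima, so that $d\asymp d_1d_2\asymp h_1h_2$.
We use $\Pi$ to improve the bounds on $\lambda_8$ and $\lambda_9$.

Restriction to $\Pi$ maps $\Lambda_Q$ onto the lattice of integral quadratic forms on $\Pi$ vanishing at $Q$.
This lattice is $\bar m\,\Pi^*$, where $\bar m\in\Pi^*$ is a primitive linear form vanishing at $Q$.
We have $|\bar m|=u/d\asymp h_3$, so the minima of $\bar m\,\Pi^*$ are $\asymp h_3/d_2$ and $\asymp h_3/d_1$.
A smooth curve $C_v$ through $Q$ does not contain the line $\P(\Pi)$, so $\bar m\,\Pi^*$ has a nonzero vector of norm at most $T$.
Hence $h_3/d_2\ll T<h_2$.

The kernel of the restriction map has rank $7$, and its minima are at most $h_2$.
So a vector of norm $t$ in the image lifts to a vector of norm $O(t+h_2)$.
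It follows that $\lambda_8\ll h_2$ and $\lambda_9\ll h_2+h_3/d_1$.
By \eqref{eq: nQ},
\[
n_Q^2\ll\frac{T^{14}h_2^4}{u^4}+\frac{T^{14}h_2^2h_3^2}{u^4d_1^2}.
\]
By \eqref{eq: number of Q}, the sum of the first term over a dyadic range is
\[
\ll T^{14}h_1^2h_2^4/h_3^2\le T^{14}(h_1h_2)^2.
\]
For the second term we count $Q$ differently.
There are $O(d_1^5d_2^3)$ choices for $\Pi$, and each contains $O(1+u^2/d)=O(u^2/d)$ primitive vectors of length $O(u)$.
The sum of the second term is therefore
\[
\ll\frac{T^{14}h_2^2h_3^2d^2}{u^2}\asymp T^{14}h_2^2.
\]
Both bounds are $O(T^{14}U^{4/3})$, because $h_2\le h_1h_2\ll U^{2/3}$.
\end{proof}

\subsection{Points on few small quadrics}

\begin{lemma}\label{lem: no small plane}
The points with $k\le6$ and $h_1>2T$ contribute $\lesssim T^{11}U^2$ to \eqref{eq: second moment}.
\end{lemma}

\begin{proof}
Restrict $\lambda_1$ to a dyadic interval, and note that $1\ll\lambda_1\le T$.
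There are $O(\lambda_1^{10})$ integral quadratic forms of norm $O(\lambda_1)$.
By Lemmas \ref{lem: minima}(3) and \ref{lem: HB}, the number of points $Q$ under consideration is $\lesssim\lambda_1^{10}U^2$.

By \eqref{eq: nQ} we have $n_Q\ll(T/\lambda_1)^k$.
If $k\le5$, this gives $n_Q^2\ll(T/\lambda_1)^{10}$.
If $k=6$, then also $n_Q\ll T^3$ by Lemma \ref{lem: minima}(4), so
\[
n_Q^2=n_Q^{1/3}\,n_Q^{5/3}\ll T\,(T/\lambda_1)^{10}.
\]
Multiplying by the number of points proves the lemma.
\end{proof}

\begin{lemma}\label{lem: small plane}
The points with $k\le6$ and $h_1\le2T$ contribute $\lesssim T^{15}U$ to \eqref{eq: second moment}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: minima}(2), we have $k=6$ and $h_2>2T$.
Write $m=m_1$ and $h=h_1$.
In a dyadic range there are $O(h^4)$ choices for $m$; fix one of them.
Let $\Pi\subset\Z^4$ be the rank $3$ lattice $m=0$.
It has covolume $h$, so it has a basis of vectors of length $O(h)$.

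Let $\bar\Lambda$ be the lattice of integral quadratic forms on $\Pi$, whose nonzero elements we call conics.
It is the quotient of the lattice of all integral quadratic forms by $m\cdot(\Z^4)^*$, and the latter has four minima $\asymp h$.
So $\bar\Lambda$ has covolume $\asymp h^{-4}$ and is generated by vectors of norm at most $1$.
For $t\gg1$ it therefore contains $O(t^6h^4)$ vectors of norm at most $t$.
By Lemma \ref{lem: HB},
\begin{align}\label{eq: conic incidences}
\#\{(c,Q):c\in\bar\Lambda\text{ smooth},\ \|c\|\le t,\ Q\in\P(\Pi),\ c(Q)=0,\ |Q|\le U\}\lesssim t^6h^4U.
\end{align}

We claim that there is an absolute constant $c_0\in(0,1)$ such that every singular conic $c\in\bar\Lambda$ through one of our points $Q$ has $\|c\|\ge c_0$.
If $c$ is singular at $Q$, then its derivative along a suitable basis vector of $\Pi$ is a nonzero element of $\Pi^*$ that vanishes at $Q$ and has norm $O(h\|c\|)$.
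If $c$ is smooth at $Q$, then $c$ is a product of two elements of $\Pi^*$, one of which vanishes at $Q$.
The other has norm $\gg1/h$, so the first again has norm $O(h\|c\|)$.
On the other hand, a nonzero element $\bar m\in\Pi^*$ vanishing at $Q$ lifts to an element of $L_Q\setminus\Z m$ of squared length at most $|\bar m|^2+h^2/4$.
This forces $|\bar m|\gg h_2\ge h$, and the claim follows.

Now let $Q$ be one of our points, lying on a smooth curve $C_v$ with $v=(q_1,q_2)$ of norm at most $T$.
Since $k=6$, the restriction of $W_Q$ to $\Pi$ is the pencil spanned by $q_1|_\Pi$ and $q_2|_\Pi$.
The base scheme of this pencil is a plane section of $C_v$.
It is finite, and at each of its points at least one of the two conics is smooth.
By Bertini's theorem the general member of the pencil is smooth, so at most three members are singular.
Let $c_1,c_2$ be a basis for the integral conics in the pencil that attains the successive minima $\mu_1\le\mu_2$.
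Then $\mu_2\le T$, and
\begin{align}\label{eq: nQ plane}
n_Q\ll\left(\frac Th\right)^4\frac{T^2}{\mu_1\mu_2}.
\end{align}

Suppose first that $\mu_1<c_0$.
Then $c_1$ is smooth, so by \eqref{eq: conic incidences} there are $\lesssim h^4U$ such points $Q$.
Using Lemma \ref{lem: minima}(4) and summing over $m$, their contribution is
\[
\lesssim h^4\cdot h^4U\cdot T^{10}h^{-4}\ll T^{14}U.
\]

Suppose next that $\mu_1\ge c_0$, and restrict $\mu_1,\mu_2$ to dyadic intervals.
The conics $c_2+jc_1$ with $|j|\le3+\mu_2/\mu_1$ pass through $Q$ and have norm at most $5\mu_2$, and all but three of them are smooth.
By \eqref{eq: conic incidences}, the number of points $Q$ is $\lesssim\mu_1\mu_2^5h^4U$.
Using \eqref{eq: nQ plane} and summing over $m$, their contribution is
\[
\lesssim h^4\cdot\mu_1\mu_2^5h^4U\cdot\frac{T^{12}}{h^8\mu_1^2\mu_2^2}=T^{12}U\,\frac{\mu_2^3}{\mu_1}\ll T^{15}U.\qedhere
\]
\end{proof}

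\begin{proof}[Proof of Theorem \ref{thm: count}]
Lemmas \ref{lem: k at least 8}, \ref{lem: k 7}, \ref{lem: no small plane} and \ref{lem: small plane} cover all relevant points, so
\[
N(T,U)\lesssim T^{18}+T^{16}U^{2/3}+T^{15}U+T^{14}U^{4/3}+T^{11}U^2.
\]
The second and third terms are weighted geometric means of the first and fourth, and can be omitted.
\end{proof}

\section{Small points on elliptic curves}\label{sec: elliptic}

Throughout this section $X$ is large, $0<\eta<1$, and $E=E_{a,b}$ satisfies $H(E)\le X^{12}$.
In particular $|a|\le X^4$ and $|b|\le X^6$.
We write $D=4a^3+27b^2$.

\subsection{Typical curves}

\begin{definition}
We say $E$ is \emph{$\eta$-typical} if:
\begin{enumerate}
\item $ab\ne0$ and $E(\Q)$ has no point of order $2$;
\item $|D|\ge X^{12-\eta}$;
\item $\sigma(D)\le X^{3\eta}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: typical}
All but $O(X^{10-\eta/3})$ of the curves with $H(E)\le X^{12}$ are $\eta$-typical.
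\end{lemma}

\begin{proof}
There are $O(X^6)$ curves with $ab=0$.
A rational point of order $2$ has integral $x$-coordinate of size $O(X^2)$, and this coordinate together with $a$ determines $b$.
So the first condition fails for $O(X^6)$ curves, and from now on we assume $a\ne0$.
For fixed $a$, the inequality $|D|<X^{12-\eta}$ confines $b$ to at most two intervals of length $O(X^{6-\eta/2})$.
So the second condition fails for $O(X^{10-\eta/2})$ curves.

If $f^2$ is the largest square dividing $D$, then $\sigma(D)\le f^3$.
It remains to count curves with $f^2\mid D$ for some $f>X^\eta$.
The congruence $27b^2\equiv-4a^3\bmod f^2$ has $O(f^\eps\gcd(a,f)^{3/2})$ solutions $b$ modulo $f^2$, and
\[
\sum_{0<|a|\le X^4}\gcd(a,f)^{3/2}\ll X^4\sum_{r\mid f}r^{1/2}\ll X^4f^{1/2+\eps}.
\]
The values $f\le X^{7/2}$ therefore contribute, after renaming $\eps$,
\[
\ll X^{4+\eps}\sum_{X^\eta<f\le X^{7/2}}f^{1/2}\left(\frac{X^6}{f^2}+1\right)\ll X^{10-\eta/2+\eps}+X^{37/4+\eps}.
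\]
If $f>X^{7/2}$, write $D=cf^2$ with $0<|c|\ll X^5$.
For fixed $a$ and $c$, the equation $27b^2-cf^2=-4a^3$ has $O(X^\eps)$ solutions with $b,f\ll X^6$, by the standard divisor bound for representations of a nonzero integer by a nondegenerate binary quadratic form.
These values contribute $O(X^{9+\eps})$.
Taking $\eps$ small in terms of $\eta$ proves the lemma.
\end{proof}

\subsection{The canonical height}

If $P\in E(\Q)$ is nonzero and $x(P)=m/e^2$ in lowest terms, put $H_X(P)=\max(|m|,X^2e^2)$.

\begin{lemma}\label{lem: canonical height}
Let $E$ be $\eta$-typical and let $P\in E(\Q)$ be nonzero.
Then
\[
\log H_X(P)-2\eta\log X-O(1)\le2\hat h(P)\le\log H_X(P)+O(1).
\]
\end{lemma}

\begin{proof}
Write $P=(m/e^2,n/e^3)$.
Then $x(2P)=F_1/F_2$, where
\[
F_1=(3m^2+ae^4)^2-8mn^2,\qquad F_2=4e^2n^2,\qquad n^2=m^3+ame^4+be^6.
\]
We regard $F_1,F_2$ as quartic forms in $(m,e^2)$.
By \cite[Sublemma VIII.4.3]{Sil09}, both $4Dm^7$ and $4De^{14}$ are combinations of $F_1$ and $F_2$ whose coefficients are cubic forms in $(m,e^2)$ over $\Z[a,b]$.
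Applying these identities to $(a/X^4,b/X^6)$ and $(m,X^2e^2)$ gives the first of the inequalities
\[
X^{-\eta}H_X(P)^4\ll\max(|F_1|,X^2|F_2|)\ll H_X(P)^4,
\]
and the second is clear.

The same identities show that $\gcd(F_1,F_2)$ divides $4D$.
Suppose that a prime $p\ge5$ divides $F_1$ and $F_2$.
Then $p\nmid e$, since $F_1\equiv m^4\bmod e$.
So $p\mid n$ and $p\mid3m^2+ae^4$.
In other words, at $x(P)$ the cubic $x^3+ax+b$ vanishes modulo $p^2$ and its derivative vanishes modulo $p$.
It follows that $p^2\mid D$.
Hence $\gcd(F_1,F_2)\le24\sigma(D)\ll X^{3\eta}$, and
\[
X^{-4\eta}H_X(P)^4\ll H_X(2P)\ll H_X(P)^4.
\]
The points $2^jP$ are all nonzero, because $E(\Q)$ has no point of order $2$.
Since $4^{-j}\log H_X(2^jP)$ tends to $2\hat h(P)$, the lemma follows by summing a geometric series.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
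We may assume that $\eps<1/2$.
Put $Y=X^{12}$, and let $\eta>0$ be small in terms of $\eps$.
Below, $C$ denotes an absolute constant whose value may change from line to line.
By Lemma \ref{lem: typical}, it suffices to count the $\eta$-typical curves $E$ having a nonzero point $P$ with
\begin{align}\label{eq: small point}
\hat h(P)\le(16-12\eps)\log X.
\end{align}

Let $E$ be such a curve.
Every nonzero point has $H_X\ge X^2$, so Lemma \ref{lem: canonical height} shows that $E(\Q)$ is torsion-free once $X$ is large.
Take $P$ to be a nonzero point of least canonical height.
Then $P$ satisfies \eqref{eq: small point}, and $P\notin2E(\Q)$.

Proposition \ref{prop: orbit} attaches to $(E,P)$ an orbit in $V(\Z)$.
This orbit determines $E$, because $E\simeq E_v$.
It satisfies the hypotheses of Proposition \ref{prop: cusp} for some $R\asymp X^{1/2}$ independent of $E$.
Apply that proposition with $Z=X^\eta$, and put
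\[
T=RZ\asymp X^{1/2+\eta}.
\]
After discarding $O(X^{10-\eta/7})$ curves, we may assume that the orbit contains a vector $v$ with $\|v\|\le T$.

Let $Q\in C_v(\Q)$ be the point given by Proposition \ref{prop: orbit}(3).
Then $x(P)$ is the product of $\Theta_v(Q)/\Omega_v(Q)$ with an element of a fixed finite subset of $\Q^\times$.
Hence
\[
H_X(P)\asymp\frac{\max\left(|\Theta_v(Q)|,\,X^2|\Omega_v(Q)|\right)}{\gcd\left(\Theta_v(Q),\Omega_v(Q)\right)}.
\]
Since $E$ is $\eta$-typical, Proposition \ref{prop: orbit}(1) gives $|\Delta(v)|\gg X^{12-\eta}$ and $\sigma(\Delta(v))\ll X^{3\eta}$.
Proposition \ref{prop: height comparison} therefore shows that
\[
H_X(P)\gg X^{14-C\eta}|Q|^8.
\]
On the other hand, \eqref{eq: small point} and Lemma \ref{lem: canonical height} give $H_X(P)\ll X^{32-24\eps+2\eta}$.
So for large $X$ we have
\[
|Q|\le U:=X^{9/4-3\eps+C\eta}.
\]

Distinct curves give distinct pairs $(v,Q)$, so the number of remaining curves is at most $N(T,U)$.
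Theorem \ref{thm: count}, applied with $\eta$ in place of $\eps$, gives
\[
N(T,U)\ll X^{C\eta}\left(X^9+X^{10-4\eps}+X^{10-6\eps}\right).
\]
If $\eta$ is small enough in terms of $\eps$, this is $O(X^{10-\eta})$.
Altogether there are $O(X^{10-\eta/7})$ exceptional curves, and the theorem holds with $\delta=\eta/84$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: coordinates}]
It suffices to treat the curves with $X^{12}/2<H(E)\le X^{12}$.
By Theorem \ref{thm: main} and Lemma \ref{lem: typical}, all but $o(X^{10})$ of them are $\frac12$-typical and satisfy $2\hat h(P)\ge(\frac83-\frac\eps2)\log H(E)$ for every nonzero $P\in E(\Q)$.
For these curves, the upper bound in Lemma \ref{lem: canonical height} gives
\[
\max\left(|m|,H(E)^{1/6}e^2\right)\gg H(E)^{8/3-\eps/2}.
\]
This implies the claim once $X$ is large.
\end{proof}

\begin{thebibliography}{AKM+01}

\bibitem[AKM+01]{AKM01}
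S.~Y. An, S.~Y. Kim, D.~C. Marshall, S.~H. Marshall, W.~G. McCallum and A.~R. Perlis,
\emph{Jacobians of genus one curves},
J. Number Theory \textbf{90} (2001), 304--315.

\bibitem[BS13]{BS13}
M.~Bhargava and A.~Shankar,
\emph{The average number of elements in the $4$-Selmer groups of elliptic curves is $7$},
arXiv:1312.7333.

\bibitem[BSk14]{BSk14}
M.~Bhargava and C.~Skinner,
\emph{A positive proportion of elliptic curves over $\Q$ have rank one},
J. Ramanujan Math. Soc. \textbf{29} (2014), 221--242.

\bibitem[BLS23]{BLS23}
T.~Browning, P.~Le Boudec and W.~Sawin,
\emph{The Hasse principle for random Fano hypersurfaces},
Ann. of Math. \textbf{197} (2023), 1115--1203.

\bibitem[Cas59]{Cas59}
J.~W.~S. Cassels,
\emph{An introduction to the geometry of numbers},
Springer, 1959.

\bibitem[CFS10]{CFS10}
J.~E. Cremona, T.~A. Fisher and M.~Stoll,
\emph{Minimisation and reduction of $2$-, $3$- and $4$-coverings of elliptic curves},
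Algebra Number Theory \textbf{4} (2010), 763--820.

\bibitem[Fis08]{Fis08}
T.~A. Fisher,
\emph{The invariants of a genus one curve},
Proc. Lond. Math. Soc. \textbf{97} (2008), 753--782.

\bibitem[FS12]{FS12}
T.~A. Fisher and G.~F. Sills,
\emph{Local solubility and height bounds for coverings of elliptic curves},
Math. Comp. \textbf{81} (2012), 1635--1662.

\bibitem[HB02]{HB02}
D.~R. Heath-Brown,
\emph{The density of rational points on curves and surfaces},
Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[HS88]{HS88}
M.~Hindry and J.~H. Silverman,
\emph{The canonical height and integral points on elliptic curves},
Invent. Math. \textbf{93} (1988), 419--450.

\bibitem[KN79]{KN79}
G.~Kempf and L.~Ness,
\emph{The length of vectors in representation spaces},
in Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

\bibitem[LT24]{LT24}
J.~Laga and J.~A. Thorne,
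\emph{$100\%$ of odd hyperelliptic Jacobians have no rational points of small height},
preprint, 2024.

\bibitem[LT25]{LT25}
J.~Laga and J.~A. Thorne,
\emph{Kummers, spinors, and heights},
preprint, 2025.

\bibitem[Lan78]{Lan78}
S.~Lang,
\emph{Elliptic curves: Diophantine analysis},
Springer, 1978.

\bibitem[LB19]{LB19}
P.~Le Boudec,
\emph{A statistical view on the conjecture of Lang about the canonical height on elliptic curves},
Trans. Amer. Math. Soc. \textbf{372} (2019), 8347--8361.

\bibitem[MSS96]{MSS96}
J.~R. Merriman, S.~Siksek and N.~P. Smart,
\emph{Explicit $4$-descents on an elliptic curve},
Acta Arith. \textbf{77} (1996), 385--404.

\bibitem[Sil09]{Sil09}
J.~H. Silverman,
\emph{The arithmetic of elliptic curves},
second edition, Springer, 2009.

\end{thebibliography}

\end{document}
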